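\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\TL}{TL}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
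\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Free actions on homology $3$-spheres]{Free actions on homology $3$-spheres and space forms in the period dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57S17; Secondary 57M60, 57Q10, 57R67, 11R27}

\begin{abstract}
We determine which finite groups act freely on an integral homology $3$-sphere. Work of J.~Milnor and R.~Lee reduces this problem to the groups $Q(8a,b,c)\times C_d$. We show that such a group acts if and only if finitely many explicit congruences can be solved in units of real abelian fields. This extends a theorem of I.~Madsen for the groups $Q(8p,q)$.

As an application, we give a necessary and sufficient condition in the cases of the existence problem for topological spherical space forms which were left open by Madsen, Thomas and Wall. We also put the condition in elementary form for several families of groups.
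\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be the quaternion group of order $8$, and let $a,b,c,d$ be pairwise coprime odd positive integers with product $m$. Define
\[ G(a,b,c,d)=C_m\rtimes Q, \]
where $Q$ centralises $C_d$ and acts on $C_a$, $C_b$, $C_c$ through its three non-trivial characters $Q\to\{\pm1\}$. This group is usually written $Q(8a,b,c)\times C_d$, and $G(a,b,1,1)$ is written $Q(8a,b)$. We call it a \textit{Milnor group} if at least two of $a,b,c$ exceed $1$. Milnor groups have cohomological period $4$ and a unique involution, but have no free orthogonal action on $S^3$ \cite{Mi57}. By geometrisation, they have no free action on $S^3$ at all.

Which finite groups act freely on an integral homology $3$-sphere? By results of Milnor \cite{Mi57} and Lee \cite{Le73}, the only candidates besides the orthogonal space form groups are the Milnor groups. Milgram \cite{Mg85} and Madsen \cite{Ma83} found that some of these act and others do not. For the groups $Q(8p,q)$ with $p$ and $q$ prime, Madsen reduced the question to explicit number theory, and Bentzen \cite{Be87} evaluated his conditions in many cases. The general case has remained open; see \cite[Problem 3.37]{Ki97}, \cite{Zi04} and \cite[Sections 7--8]{Ha15}. It cannot be decided on the subgroups $Q(8p,q)$, since $Q(24,313)$ acts whilst $Q(24,313)\times C_7$ does not \cite[Sections 7--8]{Ha15}.

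To state the answer, call a divisor $e$ of $m$ \textit{mixed} if it has a common factor with at least two of $a,b,c$, and \textit{real} if it divides one of $ab$, $ac$, $bc$. Let $K_e$ be the subfield of $\Q(\zeta_e)$ fixed by complex conjugation and by the image of $Q$ in $(\Z/e)^\times$. For a prime $p\mid m$, put
\[ \pi_p=\delta_p(\zeta_p+\zeta_p^{-1}-2),\qquad \text{where $\delta_p=1$ if $p\mid abc$ and $\delta_p=-1$ if $p\mid d$.} \]
For algebraic numbers $u,v$ prime to an integer $r$, write $u\sim v \bmod r$ if $u/v$ has odd multiplicative order modulo $r$.

\begin{definition}
The group $G(a,b,c,d)$ is \textit{admissible} if the following hold for every squarefree mixed divisor $e$ of $m$.
\begin{enumerate}
\item[(I$_e$)] There is a unit $u$ of $K_e$ such that $u\sim\prod_{q\mid e,\,q\ne p}\pi_q \bmod p$ for each prime $p\mid e$, the product being over primes $q$. If $e$ is real, we also require that $u\sim 1\bmod 4$.
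\item[(II$_e$)] If $e$ is real, there is a unit $v$ of $K_e$ such that $v\sim 2\bmod e$.
\end{enumerate}
\end{definition}

Our main result is:

\begin{thmx}\label{thmx:A}
A finite group acts freely on some integral homology $3$-sphere if and only if it acts freely and orthogonally on $S^3$ or is an admissible Milnor group.
\end{thmx}

In particular, the answer for $G(a,b,c,d)$ depends only on the sets of primes dividing $a$, $b$, $c$ and $d$, and is found by a finite computation with units. For $Q(8p,q)$, conditions (I) and (II) correspond to those of \cite[Theorem B]{Ma83}.

The topological spherical space form problem asks which finite groups act freely on a given sphere $S^n$. For $n\ge5$, the work of Madsen--Thomas--Wall \cite{MTW76,MTW83} and Lee leaves one case undecided: that in which $n\equiv3\bmod 8$ and the group contains a Milnor group (see \cite[Sections 6--8]{Ha15}). Using the actions constructed for Theorem~\ref{thmx:A}, we prove:

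\begin{thmx}\label{thmx:B}
Let $n=8k+3$ with $k\ge1$, and let $G$ be a finite group which contains a Milnor group. Then $G$ acts freely on $S^n$ by homeomorphisms if and only if:
\begin{enumerate}[\normalfont(i)]
\item $G$ has periodic cohomology, of period dividing $n+1$;
\item $G=O\rtimes Q$, where $O$ has odd order and is centralised by the centre of $Q$; and
\item every Milnor group contained in $G$ is admissible.
\end{enumerate}
\end{thmx}

Like Madsen's conditions, admissibility refers to the full unit group of a number field, and we do not have a closed form for it in general. We do have one for the following families.

\begin{thmx}\label{thmx:C}
Let $p,q,r$ denote distinct odd primes.
\begin{enumerate}[\normalfont(i)]
\item If $p\equiv3\bmod4$, then $G(p,q,1,1)$ is admissible if and only if $q\equiv1\bmod8$ and $p$ has odd order modulo $q$. For fixed $p$, these primes $q$ have density $1/48$.
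\item If $p\equiv r\equiv3\bmod4$, then $G(p,q,1,r)$ is admissible if and only if $q\equiv1\bmod8$ and both $p$ and $r$ have odd order modulo $q$.
\item Let $a>1$ be a product of primes which are all $3\bmod8$, or all $7\bmod8$. Then $G(a,q,1,1)$ is admissible for all $q$ in a set of primes of positive density.
\item Suppose that each of $a,b,c,d$ is $1$ or a prime congruent to $5\bmod8$, and that each of these primes is a fourth power modulo the others. Then $G(a,b,c,d)$ is admissible if and only if $X^2-pqY^2=-1$ has an integer solution for every pair of primes $p,q$ dividing $abc$.
\end{enumerate}
\end{thmx}

For example, $3$ has order $39$ modulo $313$ and $103\equiv3^6$, whilst $7$ is not a square. So $Q(24,313)\times C_{103}$ acts freely on a homology $3$-sphere, and we recover the fact that $Q(24,313)\times C_7$ does not. By (iii), Milnor groups which act can have arbitrarily many prime divisors. By (iv), any closed form for admissibility would have to decide instances of the negative Pell equation. The cases of Theorem~\ref{thmx:C} with only two odd primes can also be approached through Madsen's theorem, and they overlap with the computations in \cite{Mg85,Ma83,Be87}. The survey \cite[Section 7]{Ha15} records the existence of infinitely many acting groups $Q(8p,q)$ under the Generalised Riemann Hypothesis (compare \cite[Corollary E]{AKMR}); part (i) needs no such hypothesis.

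The use of Reidemeister torsion, viewed id\`elically, to evaluate space form obstructions is due to Wall \cite{Wa79}, Madsen and Milgram, and the use of linking forms is due to Pardon \cite{Pa80}. We treat the finiteness and surgery obstructions together, as one class in a group built from Fr\"ohlich's Pfaffians \cite{Fr84}. When this class vanishes we construct the action by Dehn surgery, so that no $L$-group has to be computed.

\subsection*{Organisation of the paper}
Section~\ref{s:torsion} establishes congruences for the torsion of a space form and deduces that admissibility is necessary. Section~\ref{s:construct} constructs the homology spheres and completes the proof of Theorem~\ref{thmx:A}. Theorems~\ref{thmx:B} and~\ref{thmx:C} are proved in Sections~\ref{s:high} and~\ref{s:examples}.

\section{Reidemeister torsion of space forms}\label{s:torsion}

The goal of this section is Theorem~\ref{thm:necessary}, which shows that admissibility is necessary in every dimension $8k+3$. The congruences which lead to it will be used again in Section~\ref{s:construct}.

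\subsection*{Conventions}
In Sections~\ref{s:torsion} and~\ref{s:construct}, $G=G(a,b,c,d)$ and $\cP$ is the set of primes dividing $m$. We write $z$ for the unique involution of $G$, and put $V=Q/\langle z\rangle$ and $C=C_m\times\langle z\rangle$. The two-dimensional irreducible character of $Q$ is $\rho$.

Group rings have the involution $\ol g=g^{-1}$, and $B^*$ is the conjugate transpose of a matrix $B$. A hermitian matrix over $\Z G$ or $\Z_\ell G$ is \textit{almost even} if the coefficient of $z$ in $u^*Bu$ is divisible by $2$ for every vector $u$. Equivalently, $B=Y+Y^*+D$ with $D$ a diagonal matrix over $\Z$ or $\Z_\ell$. We write $\Det_\chi(B)$ for the determinant of $B$ in a representation with character $\chi$.

In a field unramified at $2$, we have $u\sim1\bmod4$ if and only if $u$ is a square modulo $4$.

\subsection{Preliminaries on characters, Pfaffians and units}\label{ss:prelim}

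Let $s$ be the character of $C$ of order two. For a character $x$ of $C_m$, define
\[ \chi_x^+=\Ind_C^G(x),\qquad \chi_x^-=\Ind_C^G(xs). \]
Thus $\chi_1^+$ is the regular character of $V$ and $\chi_1^-=2\rho$. The determinant of $\chi_x^\pm$ at $g$ is $x(g_d)^4$, where $g_d$ is the component of $g$ in $C_d$. For $I\subseteq\cP$, let $x_I$ be the product of the $p$-primary components $x_p$ for $p\in I$. Let $\varphi_I:G\to G$ be the retraction which kills the Sylow $p$-subgroups for $p\in\cP\setminus I$. Then $\chi_x^\pm\circ\varphi_I=\chi_{x_I}^\pm$.

Let $x$ have order $e$. If $e$ is mixed, then the $\chi_x^\pm$ are the irreducible characters lying over $x$, and their field of values is $F_e=\Q(\zeta_e)^V$. This field equals $K_e$ if $e$ is real, and is otherwise a CM extension of $K_e$. If $e$ is real, mixed or not, then $\chi_x^+$ is orthogonal and $\chi_x^-$ is symplectic, since they are induced from dihedral and binary dihedral representations respectively.

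By Clifford theory, an orthogonal irreducible representation of $G$ is a tensor product of sign characters and at most two dihedral representations. It is realisable over its field of values. All other Schur indices are at most $2$, because the simple factors of $\Q G$ of degree $4$ are crossed products with cocycle in $\{\pm1\}$.

The following is Fr\"ohlich's Pfaffian \cite{Fr84}.

\begin{lemma}\label{lemma:pf}
Let $\theta$ be the character of a symplectic representation. There is a unique polynomial function $\Pf_\theta$ on hermitian matrices of a given size such that $\Pf_\theta^2=\Det_\theta$ and $\Pf_\theta(1)=1$. It has the following properties.
\begin{enumerate}[\normalfont(i)]
\item It is multiplicative in $\theta$ and under block sums. It is Galois equivariant and behaves like $\Det$ under induction and restriction. We have $\Pf_{\chi+\ol\chi}=\Det_\chi$ and $\Pf_\theta(P^*BP)=\Det_\theta(P)\Pf_\theta(B)$.
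\item If the polynomials $\Det_\theta$ and $\Det_{\theta'}$ are congruent modulo an odd prime $\fP$, then $\Pf_\theta(B)\equiv\Pf_{\theta'}(B)\bmod\fP$ for all $\fP$-integral hermitian $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\omega$ is the invariant alternating form, then $\omega(u,Bv)$ is alternating, and we take the ratio of its Pfaffian to that for $B=1$. Two polynomials with the same square agree up to sign, and the sign is found by evaluating at $1$. This proves uniqueness and (i). By Gauss's lemma $\Pf_\theta$ has $\fP$-integral coefficients, and the same argument over the residue field proves (ii).
\end{proof}

For $p\in\cP$ and $u,v\in\Q(\zeta_m)^\times$, write $u\approx_p v$ if there is an integer $r$ prime to $p$ such that $u/v\equiv r^2$ modulo every prime above $p$. For a root of unity $\zeta$ of order $p^i>1$, put $\varpi(\zeta)=\delta_p(\zeta+\zeta^{-1}-2)$. Then $\delta_p\varpi(\zeta)$ is a square in $\Z[\zeta]$. For $r$ prime to $p$, the ratio $\varpi(\zeta^r)/\varpi(\zeta)$ is the square of a real cyclotomic unit congruent to $r$. Taking norms gives
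\begin{equation}\label{eq:varpi}
\varpi(\zeta)^{p^{i-1}}\approx_p\pi_p,\qquad \pi_p^{p-1}\approx_p p^2 .
\end{equation}

\begin{lemma}\label{lemma:U}
Let $e\mid m$ be squarefree and mixed. Then {\normalfont(I$_e$)} holds if and only if there are an odd integer $N$ and an element $U\in K_e^\times$ such that $U$ is a unit away from $e$, $U\approx_p\pi_p^N$ for all $p\mid e$, and $U\sim1\bmod4$ if $e$ is real.

In this case, given integers $r_p$ prime to $p$, there is a unit $w$ of $K_e$ such that $w\sim r_p^2\bmod p$ for all $p\mid e$, and $w\sim1\bmod4$ if $e$ is real.
\end{lemma}

\begin{proof}
If $u$ satisfies (I$_e$), take $U$ to be a suitable odd power of $u^{-1}\prod_{q\mid e}\pi_q$. Conversely, suppose $U$ is given. If $\sigma(\zeta_e)=\zeta_e^r$, then $\sigma(U)/U$ is a unit congruent to $r^{2N}$ at each prime above $e$. As $N$ is odd, this provides the units $w$. For a suitable $w$, the unit $u_0=wU^{-1}\prod_{q\mid e}\pi_q^N$ satisfies $u_0\sim\prod_{q\ne p}\pi_q^N\bmod p$ for all $p\mid e$. An odd power of $u_0$ then satisfies (I$_e$).
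\end{proof}

This use of conjugation is the counterpart for torsion of Dyer's observation that automorphisms give rise to stably free Swan modules \cite[p276]{Dy76}.

\subsection{The torsion of a local space form}

Let $n=8k+3$ with $k\ge0$, and put $\nu=2k+1$. A \textit{local space form} is a closed oriented topological $n$-manifold $M$ with a connected $G$-cover $\wt M$ which has the $\Z/|G|$-homology of $S^n$. We call $M$ \textit{integral} if $\wt M$ is an integral homology sphere. We use handle decompositions, the simplicity of Poincar\'e duality and surgery below the middle dimension. These are available by \cite{KS77} if $k\ge1$, and we work smoothly if $k=0$.

Lifting the handles gives a $\Z G$-basis for $C_*(\wt M)$. For a character $\chi$ with no trivial constituent, define
\[ \tau(\chi)=\tau_M(\chi)=\Det_\chi(\partial+h:C_{\rm odd}\to C_{\rm even}), \]
where $h$ is a chain contraction over the non-trivial factors of $\Q G$. This is multiplicative and Galois equivariant in $\chi$, and is well defined up to a factor $\Det_\chi(\pm g)$ with $g\in G$. Write $\tau^\pm(x)=\tau(\chi_x^\pm)$, leaving $\tau^+(1)$ undefined. Equivalently, these are the torsions of $\wt M/C$ at $x$ and $xs$.

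By duality \cite[Section 10]{Mi66}, there is $g\in G$ such that $\tau^\pm(x^{-1})=x(g_d)^4\tau^\pm(x)$ for all $x$. Since $d$ is odd, we can choose the lifts so that $\tau^\pm(x^{-1})=\tau^\pm(x)$, and we always do so. Then $\tau^\pm(x)\in K_e$, where $e$ is the order of $x$. Fixing a generator of $C_m$, we identify $x$ with a root of unity.

\begin{lemma}\label{lemma:basic}
Let $M$ be a local space form.
\begin{enumerate}[\normalfont(i)]
\item Let $\fP$ be a prime of $\Q(\zeta_m)$ dividing $|G|$, or any prime if $M$ is integral. If the character $x$ (resp.\ $xs$) is non-trivial modulo $\fP$, then $\tau^+(x)$ (resp.\ $\tau^-(x)$) is a unit at $\fP$. Its residue depends only on the reduction of that character.
\item If $x\ne1$ has $p$-power order, then $\tau^+(x)/\varpi(x)^\nu$ is a unit at $p$. The rational number $\tau(\rho)/2^\nu$ is a unit at $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
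(i) Let $\fP\mid\ell$. The prime-to-$\ell$ part of $C$ acts trivially on $H_*(\wt M;\Z_\ell)$. Its non-trivial eigenspaces in $C_*(\wt M)\otimes\Z[\zeta_m]_\fP$ are therefore acyclic complexes of projective modules, and so are contractible. Hence the torsion is defined over $\Z[\zeta_m]_\fP$ and commutes with reduction.

(ii) The homology of $\wt M/C$ with coefficients in $\Z_p[x]$ agrees with that of $C$ in degrees below $n$, and vanishes in degree $n$. It thus consists of one copy of $\Z_p[x]/(x-1)$ in each of the $2\nu$ even degrees. This determines the valuation of the torsion. For $\rho$, argue in the same way with a character of order four of $C_m\rtimes C_4$ and the ring $\Z_2[\sqrt{-1}]$.
\end{proof}

\subsection{Congruences from bordism}

Write $\Z_2G=\prod_{e\mid m}\Lambda_e$, where $C_m$ acts on $\Lambda_e$ through characters of order $e$. Let $\Z_{(m)}$ be the ring of rationals with denominator prime to $m$, and put $\Lambda^-=\Z_{(m)}G/(1+z)$.

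\begin{lemma}\label{lemma:bordism}
Let $M$ be a local space form and let $I\subseteq\cP$. Let $\Lambda$ be either $\Lambda^-$, or a ring $\Lambda_e$ with $e$ divisible by a prime in $I$. Then there are an odd integer $j$ and an invertible hermitian matrix $B$ over $\Lambda$ such that
\[ \Det_\chi(B)=\bigl(\tau(\chi)/\tau(\chi\circ\varphi_I)\bigr)^j \]
for every character $\chi$ of even degree and trivial determinant which factors through $\Lambda$. If $\Lambda=\Lambda_e$, then $B$ is the image of an almost even matrix.
\end{lemma}

\begin{proof}
Let $f:M\to BG$ classify $\wt M$. The map $BG\to BQ$ is a $\Z[1/m]$-homology equivalence, and $f$ and $\varphi_If$ have the same composite with it. So, for some odd $j$, the union of $j$ copies of $(M,f)$ and $j$ copies of $(-M,\varphi_If)$ bounds an oriented manifold $W$ over $BG$, of dimension $4\nu$. The argument of Lemma~\ref{lemma:basic}(i) shows that $\partial W$ is $\Lambda$-acyclic.

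By surgery in the interior, we make $W\to BG\times B\mathrm{STOP}$ into a $2\nu$-connected map, using $B\mathrm{SO}$ when $n=3$. The target is $\Lambda$-acyclic, because $\langle z\rangle$ or $C_m$ is a normal subgroup of invertible order with no coinvariants on $\Lambda$. By duality, $H_*(W;\Lambda)$ is concentrated in degree $2\nu$, where it is stably free. After adding copies of $S^{2\nu}\times S^{2\nu}$, it has a basis for which $C_*(W;\Lambda)$ has trivial torsion.

Let $B$ be the intersection matrix in this basis. Since duality is simple, $C_*(W,\partial W;\Lambda)$ has trivial torsion for the dual basis. The exact sequence of the pair then shows that the torsion of $\partial W$ is $[B]^{\pm1}$ in $K_1(\Lambda)/\pm G$. Replacing $B$ by its inverse if necessary gives the formula, since $\Det_\chi(\pm g)=1$.

Finally, a free involution $z$ of a closed manifold satisfies $u\cdot zu\equiv0\bmod2$ for every middle-dimensional class $u$ \cite[Theorem VII.7.4]{Br72}. We apply this to the double of $\wt W$. As $H_{2\nu}(W;\Lambda_e)$ is a summand of $H_{2\nu}(\wt W;\Z_2)$, the last assertion follows.
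\end{proof}

Taking $\Lambda=\Lambda^-$ and $I=\emptyset$, Lemma~\ref{lemma:pf} shows that
\begin{equation}\label{eq:square}
\tau(\theta)/\tau(\rho)^{\theta(1)/2}\ \text{ is a square in }\Q(\theta)
\end{equation}
whenever $\theta$ is symplectic and $z$ acts by $-1$. A general formula for the square class of the symplectic torsion of a $3$-manifold was found by Abdurrahman--Venkatesh \cite{AV}. We will need square roots which are compatible as $\theta$ varies.

\begin{prop}\label{prop:root}
Let $M$ be a local space form and suppose that $m$ is real. Then there are an odd integer $j$ and numbers $f(x)\in K_e$, where $e$ is the order of $x$, such that $f(x)^2=\tau^-(x)^j$. They satisfy $f(x)\equiv f(x')\bmod\fP$ whenever $\fP\mid m$ and $x\equiv x'\bmod\fP$.
\end{prop}

\begin{proof}
Take $\Lambda=\Lambda^-$ and $I=\emptyset$ in Lemma~\ref{lemma:bordism}, put $f(x)=\Pf_{\chi_x^-}(B)\,\tau(\rho)^j$, and apply Lemma~\ref{lemma:pf}.
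\end{proof}

Next let $\cO=\Z_2\otimes\Z[\zeta_m]$. We note that
\begin{equation}\label{eq:norm}
\Det_{\chi_1^+}(A)\sim1\bmod4\quad\text{for every invertible matrix $A$ over }\cO[V].
\end{equation}
Indeed, write $V=\langle g,h\rangle$ and $\det A=\alpha+\beta g$ with $\alpha,\beta\in\cO[\langle h\rangle]$. Then $\alpha^2-\beta^2=\gamma+2\gamma'h$ for some $\gamma,\gamma'\in\cO$, and the norm to $\cO$ is $\gamma^2-4\gamma'^2$.

\begin{prop}\label{prop:mod4}
Let $M$ be a local space form and let $x$ have order $e>1$. If $e\mid d$, then $\tau^+(x)\sim1\bmod4$. If $e$ is real, then $-\tau^+(x)\sim1\bmod4$.
\end{prop}

\begin{proof}
If $e\mid d$, then $x$ and the projection to $V$ define a map $\Z G\to\cO[V]$ over which $M$ is acyclic. The claim follows from \eqref{eq:norm}.

Now suppose that $e$ divides one of $a,b,c$. The stabiliser of $x$ is $H=C_m\rtimes\langle g\rangle$, where $g$ has order four. The character $x$ defines a map $\Z H\to\cO[\langle g\rangle]$ over which $\wt M/H$ is acyclic, with torsion $\alpha=\sum_{r=0}^3\alpha_rg^r$, say. Put $\beta=\alpha_0+\alpha_2$, $\beta'=\alpha_1+\alpha_3$ and $i=\sqrt{-1}$. Then
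\[ \tau^+(x)=\alpha(1)\alpha(-1)=\beta^2-\beta'^2,\qquad \alpha(i)\equiv\beta+\beta'i\bmod2 . \]
Here $\alpha(i)=\tau(\theta)$ for a two-dimensional binary dihedral character $\theta$. By \eqref{eq:square}, Lemma~\ref{lemma:basic}(ii) and the identity $2=-i(1+i)^2$, we have $\alpha(i)\equiv i\gamma^2\bmod2$ for some unit $\gamma$ of $\cO[i]$. Squares in $\cO[i]$ are congruent modulo $2$ to elements of $\cO$. Hence $\beta$ is even and $\tau^+(x)\equiv-\beta'^2\bmod4$.

Finally, suppose that $e$ is real and mixed, say $e\mid ab$. Apply Lemma~\ref{lemma:bordism} to $\Lambda_e$, with $I$ the set of primes dividing $a$. By the previous case, it suffices to show that $\Det_{\chi_x^+}(B)\sim1\bmod4$. Let $R=\Z_2\otimes\cO_{F_e}$. The character $\chi_x^+$ is afforded by the $R$-module $\Z_2\otimes\Z[\zeta_e]$, with invariant form $\langle u,v\rangle=\Tr(u\ol v)$. This form is unimodular because $2$ is unramified, and even because complex conjugation lies in $V$. As $B$ is almost even, the form $\langle u,Bv\rangle$ is also even and unimodular. Every such form over $R$ is an orthogonal sum of planes with determinant $-1\bmod4$. The ratio $\Det_{\chi_x^+}(B)$ of the two determinants is therefore a square modulo $4$.
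\end{proof}

\begin{corollary}\label{cor:levelp}
If $M$ is integral and $x\ne1$ has $p$-power order, then $-\tau^+(x)\approx_p\varpi(x)^\nu$.
\end{corollary}

\begin{proof}
Let $x$ have order $p^i$. By Lemma~\ref{lemma:basic}, $v=-\tau^+(x)/\varpi(x)^\nu$ is a unit of $\Q(x+x^{-1})$. By Proposition~\ref{prop:mod4} and the definition of $\delta_p$, we have $v\sim1\bmod4$. So the norm of $v$ is $1$. If $r\in\F_p$ is the residue of $v$, this gives $r^{p^{i-1}(p-1)/2}=1$, and so $r$ is a square.
\end{proof}

\subsection{Admissibility is necessary}

\begin{thm}\label{thm:necessary}
If $G(a,b,c,d)$ acts freely on a closed manifold with the integral homology of $S^{8k+3}$, then it is admissible.
\end{thm}

\begin{proof}
The action preserves orientation by the Lefschetz fixed point theorem. Let $e$ be a squarefree mixed divisor of $m$. By restricting to $C_e\rtimes Q$ we may assume that $e=m$. Let $x$ be faithful and define
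\[ U=\prod_{\emptyset\ne I\subseteq\cP}\bigl(-\tau^+(x_I)\bigr)^{(-1)^{|I|-1}}\in K_e . \]
By Lemma~\ref{lemma:basic}(i), $U$ is a unit away from $e$. For non-empty $I$ not containing $p$, the factors indexed by $I$ and $I\cup\{p\}$ cancel modulo the primes above $p$. Hence $U\approx_p-\tau^+(x_p)\approx_p\pi_p^\nu$ by Corollary~\ref{cor:levelp}. If $e$ is real, then $U\sim1\bmod4$ by Proposition~\ref{prop:mod4}. Lemma~\ref{lemma:U} now gives (I$_e$).

If $e$ is real, form the same product from the numbers $f(x_I)$ of Proposition~\ref{prop:root}. These are units, since $x_Is$ does not have prime power order. Modulo each prime above $e$, the product is congruent to $f(1)=\pm\tau(\rho)^j=\pm2^{\nu j}$. Adjusting the sign and taking an odd power gives (II$_e$).
\end{proof}

\section{Constructing free actions on homology $3$-spheres}\label{s:construct}

We now prove the converse of Theorem~\ref{thm:necessary} in dimension three. Section~\ref{ss:local} constructs local space forms. Section~\ref{ss:obstruction} defines the obstruction to making them integral, and Section~\ref{ss:evaluate} evaluates it.

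\subsection*{Conventions}
A \textit{manifold over $G$} is a closed connected oriented $3$-manifold $M$ with a surjection $\pi_1(M)\to G$. It represents a class in $H_3(G)=\Omega_3(BG)$, and every class arises in this way. We write $T(M)=H_1(\wt M;\Z)$ and $T_\ell(M)=T(M)\otimes\Z_\ell$. When $T(M)$ is finite, it carries a non-singular hermitian linking form with values in $\Q G/\Z G$.

\subsection{Preliminaries on equivariant surgery}

All links in $M$ will be framed, with components which map trivially to $G$ and come with chosen lifts to $\wt M$. If $T(M)$ is finite, such a link has a hermitian linking matrix $L$ over $\Q G$, which reduces to the linking form on the classes of the lifts. The following facts are standard.

\begin{lemma}\label{lemma:surgery}
Two manifolds over $G$ represent the same class if and only if they are related by surgery on a link. Suppose that $T(M)$ is finite and that $M'$ is obtained from $M$ by surgery on a link with matrix $L$.
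\begin{enumerate}[\normalfont(i)]
\item The link can be altered so as to add to $L$ any almost even matrix over $\Z G$.
\item If $|T(M)|$ is odd, then $L$ is almost even over $\Z_2G$.
\item If $L$ is invertible over $\Q G$, then $|T(M')|=|T(M)|\cdot|\det_\Q L|$, and $\tau_{M'}(\chi)=\tau_M(\chi)/\Det_\chi(L)$ up to the usual indeterminacy. If moreover $\ell\nmid|G|$ and $A$, $A'$ are square presentation matrices for $T_\ell(M)$, $T_\ell(M')$, then $\Det_\chi(A')/\Det_\chi(AL)$ is a unit for every $\chi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both ends of a connected bordism surject onto $G$, so its $1$-handles and $3$-handles can be traded for $2$-handles. This gives the first statement. For (i), a crossing change along an arc representing $g$ adds $\pm g$ to $L_{ij}$ and $\pm\ol g$ to $L_{ji}$, and a change of framing adds an integer to $L_{ii}$.

Let $W$ be the trace of the surgery. Then $L$ is the intersection matrix of $H_2(\wt W;\Q)$ in the basis given by the cores of the handles. So (ii) follows as at the end of the proof of Lemma~\ref{lemma:bordism}. The complexes $C_*(\wt W,\wt M)$ and $C_*(\wt W,\wt M')$ are free on the cores and the cocores, and the two resulting bases of $H_2(\wt W;\Q)$ differ by $\pm L$. Comparing the exact sequences of the two pairs gives (iii).
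\end{proof}

\subsection{Existence of local space forms}\label{ss:local}

Free actions on local homology $3$-spheres were constructed by Pardon \cite{Pa80} and Sawin--Wood \cite{SW24}. We need to prescribe the class in $H_3(G)\cong\Z/|G|$, so we include a proof. Its first step is the argument of Cooper--Long \cite{CL00}.

\begin{lemma}\label{lemma:parity}
Let $M$ be a manifold over $G$. Let $S$ be an absolutely simple $G$-module over a finite field of characteristic $\ell$, with an invariant non-degenerate alternating form. Then $\Hom_G(T(M),S)$ has even dimension.
\end{lemma}

\begin{proof}
We have $H^*(G;S)=0$. For $\ell=2$ this holds because $S^{C_m}=0$. For odd $\ell$ it holds because $\dim S>1$ and the Sylow $\ell$-subgroup is normal and cyclic. Hence $\Hom_G(T(M),S)\cong H^1(M;S)$.

By \cite[Theorem 1.1(3)]{SW24}, $\dim H^1(M;S)$ is even if $\ell$ is odd. Let $\ell=2$. By \cite[Theorem 1.1(4)]{SW24}, the parity of this dimension is the value on $[M]$ of a certain mod $2$ cohomology class of the affine symplectic group, provided the representation lifts to that group. It lifts already on $G$, since the obstruction lies in $H^2(G;S^\vee)=0$. So the parity depends only on the $2$-primary part of $[M]\in H_3(G)$.

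We may therefore replace $M$ by a connected sum of copies of $S^3/Q$ and $S^1\times S^2$. Since $\dim S$ is even, it suffices to show that the space of crossed homomorphisms $Q\to S$ has even dimension. Now $S$ is induced from the stabiliser of a character $x\ne1$ which is conjugate to $x^{-1}$. Its restriction to $Q$ is thus the permutation module on the cosets of a non-trivial cyclic subgroup. So $H^0(Q;S)$ and $H^1(Q;S)$ are both one-dimensional, which gives the result.
\end{proof}

\begin{prop}\label{prop:local}
Every generator $\alpha$ of $H_3(G)$ is represented by a local space form.
\end{prop}

\begin{proof}
Let $M$ represent $\alpha$, and choose a link whose preimage generates $H_1(\wt M;\Q)$. Let $X$ be the exterior of the preimage, with meridians $\mu_i$ and longitudes $\lambda_i$. The map $H_1(\partial X;\Q)\to H_1(X;\Q)$ is onto with Lagrangian kernel. The complexification of a real Lagrangian is transverse to the span of the $\lambda_i+\sqrt{-1}\mu_i$. Hence the classes $\lambda_i+t\mu_i$ form a basis of $H_1(X;\Q)$ for all but finitely many integers $t$. After surgery we may thus assume that $T=T(M)$ is finite. As $\alpha$ is invertible in Tate cohomology, $T$ is cohomologically trivial \cite[Section 2]{AH19}.

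Choose a link with $r$ components whose lifts generate $T$, and let $L$ be its matrix. Fix a prime $\ell$ dividing $|G|$ and put $\Lambda=\Z_\ell G$. The kernel of $\Lambda^r\to T_\ell$ is projective and rationally free, so it equals $A\Lambda^r$ for a square matrix $A$. Since the linking form is non-singular, this kernel is $\{v\in\Lambda^r:Lv\in\Lambda^r\}$. So the map $(A,LA):\Lambda^r\to\Lambda^{2r}$ has torsion-free cokernel, and is therefore split injective.

We claim that $LA+YA$ is invertible for some almost even $Y$ over $\Lambda$. Granting this, we choose one almost even $Y$ over $\Z G$ which works for all $\ell$ dividing $|G|$, by the Chinese remainder theorem. Lemma~\ref{lemma:surgery}(i) and (iii) then show that surgery with matrix $L+Y$ gives a local space form.

The claim can be checked modulo the radical of $\Lambda$. There $Y$ can be any matrix $y+y^*$, and on the trivial factor it can be any symmetric matrix. The image of $(A,LA)$ is a Lagrangian, and we need it to be transverse to the graph of $-Y$. On a pair of simple factors exchanged by the involution, we may choose $Y$ freely on the first. Transversality on the second follows by taking orthogonal complements.

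Now consider a simple factor preserved by the involution, with simple module $S$. Let $W_0$ be the image of $A$ on $S^r$. The Lagrangian determines a form $\beta$ on $W_0$ with the same symmetry as the invariant form on $S$, and transversality means that $\beta+Y|_{W_0}$ is non-degenerate. This can be arranged if the form on $S$ is hermitian, or if it is symmetric and either $\ell$ is odd or $S$ is trivial, since $Y|_{W_0}$ is then arbitrary.

In the remaining cases the form on $S$ is alternating; for $\ell=2$, this is because $v\mapsto\langle v,v\rangle$ is an invariant semilinear functional. Then $Y|_{W_0}$ is an arbitrary alternating form, and $\dim W_0=r\dim S-\dim\Hom_G(T,S)$ is even by Lemma~\ref{lemma:parity}. This suffices if $\beta$ is alternating. Otherwise $\ell=2$, and $\beta$ differs by an alternating form from a form with an orthonormal basis.
\end{proof}

\subsection{The obstruction}\label{ss:obstruction}

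Let $R^s(G)$ be the group generated by the characters of symplectic representations. It has a basis consisting of the symplectic irreducible characters and the sums $\chi+\ol\chi$ for the other irreducible $\chi$. Put $F=\Q(\zeta_{8m})$. For a commutative $\Q$-algebra $A$, define
\[ \cH(A)=\Hom_{\Gal(F/\Q)}\bigl(R^s(G),(F\otimes A)^\times\bigr). \]
An invertible hermitian matrix $B$ over $AG$ has a Pfaffian $\Pf(B)\in\cH(A)$. The Pfaffians of the invertible almost even matrices over $\Z_\ell G$ form a subgroup $D_\ell\le\cH(\Q_\ell)$. With $\mathbb{A}_f$ the finite ad\`eles, we set
\[ \cC(G)=\cH(\mathbb{A}_f)\Big/\Bigl(\cH(\Q)\cdot\prod_\ell D_\ell\Bigr). \]
Call $x$ \textit{full} if $x_p\ne1$ for all $p\in\cP$, and call a basis element of $R^s(G)$ full if it lies over a full $x$.

\begin{lemma}\label{lemma:D}
Let $f\in\cH(\Q_\ell)$ take unit values.
\begin{enumerate}[\normalfont(i)]
\item If $\ell\nmid|G|$, then $f$ is the Pfaffian of a hermitian unit of $\Z_\ell G$.
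\item If $\ell$ is odd and all values of $f$ are $\sim1\bmod\ell$, then an odd power of $f$ lies in $D_\ell$.
\item Let $\ell=2$ and let $G$ be a Milnor group. Suppose that $f$ is trivial on the basis elements which are not full. If $m$ is real, suppose also that $f(2\chi_x^+)\sim1\bmod4$ for all full $x$. Then an odd power of $f$ lies in $D_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The ring $\Z_\ell G$ is a product of matrix rings over unramified extensions of $\Z_\ell$. The claim is clear on two factors exchanged by the involution. On any other factor, the involution is the adjoint for a unimodular form $h$, and the hermitian units are the $h^{-1}h'$ with $h'$ a unimodular form of the same type. The determinant of $h'$, or its Pfaffian in the alternating case, can be any unit fixed by the involution.

(ii) The group $D_\ell$ contains the Pfaffians of the central hermitian units near $1$, so it is open. Suitable odd powers of $f$ converge to $1$.

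(iii) We may work on one factor $\Lambda_e$ at a time, where $e$ is the order of a full $x$, taking the identity matrix on the others. Put $R=\Z_2\otimes\cO_{F_e}$. Then $\Lambda_e$ is a crossed product for a Galois extension of the group ring $R[z]$ with group $V$. It is therefore Azumaya, and it is isomorphic to $M_4(R[z])$ since $R[z]$ is a product of complete local rings with finite residue fields. So $(\Det_{\chi_x^+}(P),\Det_{\chi_x^-}(P))$, for $P\in\Lambda_e^\times$, runs over all pairs of units $(u^+,u^-)$ which are congruent modulo $2$.

Any two units become congruent modulo $2$ after raising to an odd power. If $m$ is not real, the elements $P^*P$ then suffice, because the norm of an \'etale quadratic extension of such rings is onto on units.

If $m$ is real, the Pfaffians of $P^*P$ at $2\chi_x^+$ and $\chi_x^-$ are $(u^+)^2$ and $u^-$. So it remains to realise each $1-4w$, for $w\in R$, as a value of $\Det_{\chi_x^+}$. The involution on $\Lambda_e/(z-1)=M_4(R)$ is the adjoint for the unimodular trace form $h$. The elements $y+\ol y$ of this ring include $\beta=2wE_{11}h$ and $\beta'=2h^{-1}E_{11}$, where $E_{11}$ is the matrix unit. The matrix $\left(\begin{smallmatrix}\beta&1\\1&\beta'\end{smallmatrix}\right)$ has determinant $1-4w$. It lifts to a matrix $Y+Y^*$ over $\Lambda_e$, which is invertible since $z-1$ lies in the radical.
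\end{proof}

A hermitian matrix $B$ \textit{presents} a linking form if that form is isomorphic to the form $u^*B^{-1}v$ on the cokernel of $B$. For $\ell\nmid|G|$, every non-singular linking form over $\Z_\ell G$ has such a presentation. Indeed, it is an orthogonal sum of forms $\ell^{-r}h_r$ on modules $P_r/\ell^rP_r$, where $h_r$ is a unimodular form on a projective module $P_r$. We add a unimodular form to $\bigoplus(P_r,\ell^rh_r)$ to make the module free.

Let $M$ be a local space form of dimension three. For $\ell\nmid|G|$, choose $B_\ell$ presenting the linking form on $T_\ell(M)$ and put $\fo_\ell=\Pf(B_\ell)$. For $\ell$ dividing $|G|$, put $\fo_\ell=1$. Let $o(M)\in\cC(G)$ be the class of $\fo=(\fo_\ell)$. The valuations of $\fo_\ell^2=\Det(B_\ell)$ depend only on $T_\ell(M)$, so $o(M)$ is well defined by Lemma~\ref{lemma:D}(i).

\begin{prop}\label{prop:obstruction}
The class $o(M)$ depends only on $\alpha=[M]\in H_3(G)$; we denote it by $o(\alpha)$. It vanishes if and only if $\alpha$ is represented by an integral space form.
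\end{prop}

\begin{proof}
Two local space forms representing $\alpha$ are related by a surgery, with matrix $L$ say. By Lemma~\ref{lemma:surgery}, $\Pf(L)\in\cH(\Q)$ lies in $D_\ell$ for $\ell$ dividing $|G|$. For the other $\ell$, it equals the ratio of the two elements $\fo_\ell$ up to units. This proves the first claim. Clearly $o(M)=0$ if $M$ is integral.

Suppose that $o(M)=0$. Then there is $f\in\cH(\Q)$ with $f\in\fo_\ell D_\ell$ for all $\ell$. So, for every prime $\ell$, there is an almost even matrix $B_\ell$ over $\Z_\ell G$ which presents $T_\ell(M)$ and has $\Pf(B_\ell)=f$. By Lemma~\ref{lemma:D}(i), we may take these matrices to have a common size $r\ge3$.

We first find a hermitian $r\times r$ matrix $B_0$ over $\Q G$, with $\Pf(B_0)=f$, which is congruent to $B_\ell$ over $\Q_\ell G$ for every $\ell$. We work on each simple factor of $\Q G$, using Section~\ref{ss:prelim}, Morita equivalence and the classification of forms over local and global fields \cite[Chapters 6 and 10]{Sc85}.

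\textit{Symplectic factors.} At a finite place, forms are classified by rank. Scaling one entry of a diagonal form by an element of the centre multiplies the Pfaffian by that element. So any Pfaffian occurs.

\textit{Unitary factors.} At a finite place, forms are classified by rank and by determinant modulo norms. It suffices to see that each non-zero element of the real subfield of the centre is the reduced norm of a hermitian element of the underlying division algebra. This is clear for a field. For a quaternion algebra, the reduced norm on hermitian elements is a quaternary quadratic form which is indefinite at each real place, and so is universal.

\textit{Orthogonal factors.} We need a quadratic space of dimension at least three over a totally real field, with given determinant and given completions at the finite places. Almost all of these completions are unimodular. We choose the signatures to match the signs of the determinant. Changing the number of negative squares by two at one real place changes the Hasse invariant there. So Hilbert reciprocity can be satisfied and the space exists. A change of basis gives the exact determinant.

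Write $B_\ell=P_\ell^*B_0P_\ell$ with $P_\ell\in\GL_r(\Q_\ell G)$. For almost all $\ell$ we may take $B_\ell=B_0$ and $P_\ell=1$. Comparing Pfaffians gives $\Det_\theta(P_\ell)=1$ for all $\theta\in R^s(G)$. So, at each place, the reduced norm of $P_\ell$ is $1$ on a symplectic factor, $\pm1$ on an orthogonal factor, and an element of norm one on a unitary factor. All these values are reduced norms of local isometries of $B_0$. Composing with such isometries, we may assume that every $P_\ell$ has reduced norm $1$.

The lattice in $(\Q G)^r$ with completions $P_\ell(\Z_\ell G)^r$ is locally free. Its stable class is given by the reduced norms of the $P_\ell$, and stably free $\Z G$-modules of rank at least two are free \cite[\S49]{CR87}. So the lattice is free. The matrix $B$ of $B_0$ in a basis is congruent to $B_\ell$ over $\Z_\ell G$ for all $\ell$. Hence $B$ is an almost even matrix over $\Z G$ which presents the linking form of $M$.

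Choose a link whose lifts represent the corresponding generators of $T(M)$, and let $L$ be its matrix. Then $L-B^{-1}$ has entries in $\Z G$. It is almost even, because both $L$ and $B^{-1}$ are almost even over $\Z_2G$. By Lemma~\ref{lemma:surgery}(i) we can arrange that $L=B^{-1}$. Surgery then gives a manifold $M'$ with $|T(M')|=|T(M)|/|\det_\Q B|=1$.
\end{proof}

The definitions of $\cC$ and $o$, and the first paragraph of this proof, apply to every subgroup $H\le G$. Induction and restriction of characters give maps $\cC(G)\to\cC(H)\to\cC(G)$. The first sends $o(\alpha)$ to $o(\alpha|_H)$, where $\alpha|_H$ is the transfer. The ring generated by the permutation characters therefore acts on $\cC(G)$, by $(\omega f)(\theta)=f(\omega\theta)$, and
\begin{equation}\label{eq:induction}
o(\alpha|_H)=0\quad\Longrightarrow\quad \Ind_H^G(1)\cdot o(\alpha)=0 .
\end{equation}

\begin{lemma}\label{lemma:four}
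For every generator $\alpha$ of $H_3(G)$, we have $4\,o(\alpha)=0$.
\end{lemma}

\begin{proof}
In $V$, twice the trivial character is an integer combination of permutation characters for proper subgroups. Each subgroup $C_m\rtimes C_4$ is cyclic, or maps onto a dihedral group $C_r\rtimes C_2$ in which $C_r$ and $C_2$ have cyclic preimages. In that dihedral group, $2=\Ind_{C_r}(1)+2\Ind_{C_2}(1)-\Ind_1(1)$. So $4$ is an integer combination of characters $\Ind_H^G(1)$ with $H$ cyclic. For such $H$, the class $\alpha|_H$ is represented by a lens space, and \eqref{eq:induction} applies.
\end{proof}

\subsection{Evaluating the obstruction}\label{ss:evaluate}

A generator $\alpha$ of $H_3(G)=\widehat H^{-4}(G)$ has an inverse $\kappa\in H^4(G)$. We fix signs so that $\kappa$ is the $k$-invariant when $\alpha$ comes from an integral space form. For a free unitary representation, $\kappa$ is then the second Chern class.

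Call $\alpha$ and $\kappa$ \textit{standard} if $\kappa|_Q=c_2(\rho)$ and if, for each $p\in\cP$, the restriction of $\kappa$ to the Sylow $p$-subgroup is $-\delta_pu^2$ for some generator $u$ of $H^2$. Standard classes exist, and they restrict to standard classes on the subgroups $C_e\rtimes Q$. If $G$ is not a Milnor group, it is the product of a binary dihedral group and $C_d$. Every standard class then comes from a free unitary action on $S^3$, obtained by tensoring faithful irreducible representations of the two factors.

Let $M$ be a local space form representing a standard class, and put $T=T(M)$. Write $T_H$ for the coinvariants of a subgroup $H$. Define
\[ t(x)=-\tau^+(x)\quad(x\ne1),\qquad t(1)=\pm|T_C|^{-1}, \]
where the sign is chosen so that $t(1)\equiv1\bmod4$. Let $\ell\nmid|G|$. On the non-trivial factors of $\Z_\ell G$, the complex $C_*(\wt M)$ is equivalent to the map $B_\ell$, placed in degrees $2$ and $1$. Together with the definition of $t(1)$, this shows that, for all $x$,
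\begin{equation}\label{eq:away}
t(x)\Det_{\chi_x^+}(B_\ell)\ \text{ and }\ \tau^-(x)\Det_{\chi_x^-}(B_\ell)\ \text{ are units at $\ell$.}
\end{equation}

\begin{lemma}\label{lemma:levelp}
If $x\ne1$ has $p$-power order, then $t(x)/t(1)\approx_p\varpi(x)$.
\end{lemma}

\begin{proof}
Let $H$ be generated by $Q$ and the Sylow $p$-subgroup. By Lemma~\ref{lemma:surgery}, $\wt M/H$ is obtained from a unitary space form $S^3/H$ by surgery. Its matrix $L$ has entries in $\Z H$ and presents $T$. Put $\Delta=\Det_{\chi_1^+}(L)$. Then $\Delta=\pm|T_{C\cap H}|$, and $\Delta\equiv1\bmod4$ by \eqref{eq:norm}. Moreover $\Det_{\chi_x^+}(L)\equiv\Delta$ modulo the primes above $p$.

Let $y$ run over the characters of $C_m$ of order prime to $p$; their number is odd. Up to a root of unity of $p$-power order, the torsion of $\wt M/H$ at $\chi_x^+$ is $\prod_y\tau^+(xy)$. So Lemma~\ref{lemma:surgery}(iii) and Corollary~\ref{cor:levelp}, applied to $S^3/H$, give
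\[ \Delta\prod_y t(xy)\approx_p\varpi(x). \]
By Lemma~\ref{lemma:basic}(i), we may replace $t(xy)$ by $t(y)$ for $y\ne1$. It therefore suffices to show that $\gamma=\Delta\prod_yt(y)$ is the square of a rational number prime to $p$.

Since $t(y)=t(y^{-1})$, the product $\prod_{y\ne1}t(y)$ is the square of a rational number, and this is prime to $2p$ by Lemma~\ref{lemma:basic}(i). So $\gamma$ is prime to $2p$, has even valuation at every prime dividing $|G|$, and is $1\bmod4$. As $\sum_y\chi_y^+=\Ind_{C\cap H}^G(1)$, it follows from \eqref{eq:away} that $\gamma$ is a unit at all other primes. Hence $\gamma$ is a square.
\end{proof}

\begin{thm}\label{thm:sufficient}
If $G(a,b,c,d)$ is admissible, then every standard class $\alpha$ is represented by an integral space form.
\end{thm}

\begin{proof}
We use induction on $m$, and may assume that $G$ is a Milnor group. By Propositions~\ref{prop:local} and~\ref{prop:obstruction}, we must show that $o=o(\alpha)$ vanishes. Let $M$, $\fo$ and $t$ be as above, and let $e$ be the product of the primes in $\cP$.

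\textit{Step 1: reduction to the full characters.} For $p\in\cP$, let $\omega_p$ be the permutation character of $G$ on the cosets of $C_{m/p}\rtimes Q$. This subgroup is admissible, so $\omega_po=0$ by induction and \eqref{eq:induction}. Put
\[ \omega=\prod_{p\in\cP}(\omega_p-1)(\omega_p-p),\qquad \Pi\theta=\sum_{I\subseteq\cP}(-1)^{|\cP\setminus I|}\,\theta\circ\varphi_I . \]
Then $\omega o=e\,o$. If $p\notin I$, then $\omega_p$ takes only the values $1$ and $p$ on $\varphi_I(G)$, and so $\omega\circ\varphi_I=0$. Hence $\Pi(\omega\theta)=\omega\theta$ for all $\theta$. If $o'$ denotes the class of $\fo\circ\Pi$, it follows that $e\,o=\omega o'$. By Lemma~\ref{lemma:four}, it suffices to prove that $o'$ has odd order.

The operator $\Pi$ kills the basis elements which are not full. Let $x$ be full, of order $e'$, and let $\theta$ be the basis element containing $\chi_x^+$ or $\chi_x^-$. We will find an odd integer $N$ and an element $\gamma\in K_{e'}^\times$ such that:
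\begin{enumerate}[(a)]
\item $\gamma\cdot\fo_\ell(\Pi\theta)^N$ is a unit for every $\ell\nmid|G|$;
\item $\gamma\sim1\bmod m$;
\item $\gamma$ is a unit at $2$, and $\gamma\sim1\bmod4$ if $m$ is real and $\theta=2\chi_x^+$.
\end{enumerate}
We do this for one $\theta$ in each Galois orbit, passing to a common $N$. The elements $\gamma$ then define an element of $\cH(\Q)$ which is trivial on the other basis elements. By Lemma~\ref{lemma:D}, its product with $(\fo\circ\Pi)^N$ has an odd power in $\prod D_\ell$, as required.

For a function $h$ on characters, write $h[x]=\prod_{I\subseteq\cP}h(x_I)^{(-1)^{|\cP\setminus I|}}$.

\textit{Step 2: the character $\chi_x^+$.} By \eqref{eq:away} and Proposition~\ref{prop:mod4}, the element $t[x]$ satisfies (a) and (c). Put $\gamma_0=t[x]^{(-1)^{|\cP|-1}}$. Cancelling factors in pairs as in Theorem~\ref{thm:necessary}, and using Lemma~\ref{lemma:levelp}, we obtain
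\[ \gamma_0\approx_p t(x_p)/t(1)\approx_p\varpi(x_p)\qquad(p\in\cP). \]
Let $n_0=e'/e$. If $x_p$ has order $p^i$, then $n_0/p^{i-1}\equiv n_0\bmod p-1$. So \eqref{eq:varpi} gives $\gamma_0^{n_0}\approx_p\pi_p^{n_0}p^{2k_p}$ for some integer $k_p$. With $\lambda=\prod_pp^{k_p}$, this says that $\gamma_0^{n_0}\lambda^{-2}\approx_p\pi_p^{n_0}$ for all $p\in\cP$.

By (I$_e$) and Lemma~\ref{lemma:U}, we have an element $U\in K_e\subseteq K_{e'}$ with $U\approx_p\pi_p^{N_0}$ and $N_0$ odd. The element $(\gamma_0^{n_0}\lambda^{-2})^{N_0}U^{-n_0}$ still satisfies (a) and (c), and it is $\approx_p1$ for every $p\in\cP$. Multiplying it by one of the units $w$ of Lemma~\ref{lemma:U} achieves (b).

\textit{Step 3: the character $\chi_x^-$.} Suppose first that $m$ is real, so that $\theta=\chi_x^-$. Take $f$ and $j$ from Proposition~\ref{prop:root}. Then $f[x]$ satisfies (a) with $N=j$, by \eqref{eq:away}. It satisfies (b), because its factors cancel in pairs modulo each prime above $m$. By Lemma~\ref{lemma:basic}, it is the product of $2^{\pm j}$ and a unit at $2$. With $v$ as in (II$_e$), we take $\gamma=f[x](v/2)^{\pm j}$.

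If $m$ is not real, then $\tau^-[x]$ satisfies (a) and (b) for the same reasons, and is the product of $4^{\pm1}$ and a unit at $2$. Lemma~\ref{lemma:U} provides a unit $w\sim4\bmod e$, and we take $\gamma=\tau^-[x](w/4)^{\pm1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmx:A}}

Suppose that a finite group acts freely on a homology $3$-sphere and has no free orthogonal action on $S^3$. By \cite[Section 3]{Mi57}, it is the product of a cyclic group of coprime order with either a group $Q(8n,k,l)$ or a generalised binary octahedral group. The octahedral groups in question, and the groups $Q(8n,k,l)$ with $n$ even, are excluded by \cite[Corollaries 4.15 and 4.17]{Le73} (see also \cite[Section 4]{AH19}). So the group is a Milnor group, and it is admissible by Theorem~\ref{thm:necessary}. The converse follows from Theorem~\ref{thm:sufficient}. \qed

\section{Space forms in dimension $8k+3$}\label{s:high}

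In this section $n=8k+3\ge11$ and $\nu=2k+1$. We pass from homology $3$-spheres to $S^n$ by taking joins, and then use induction to reach general groups.

\subsection{Preliminaries on Swan complexes}

Let $G$ have period dividing $n+1$. Each generator $g$ of $H^{n+1}(G)\cong\Z/|G|$ is the $k$-invariant of a finitely dominated complex $X_g$, unique up to homotopy, with fundamental group $G$ and universal cover homotopy equivalent to $S^n$. Its finiteness obstruction $\sigma(g)\in\wt K_0(\Z G)$ satisfies $\sigma(rg)=\sigma(g)+S(r)$, where $S:(\Z/|G|)^\times\to\wt K_0(\Z G)$ is the Swan homomorphism \cite{Sw60}. We use the following results.
\begin{enumerate}[(1)]
\item The element $2\sigma(g)$ lies in the image of $S$ \cite{Wa79}.
\item An element of $\wt K_0(\Z G)$ which restricts to zero on every $2$-hyperelementary subgroup has odd order \cite[\S49]{CR87}.
\item A finite complex $X_g$ admits topological normal invariants \cite[Section 3]{MTW76}. It is homotopy equivalent to a closed manifold provided that two conditions hold \cite[Section 4]{MTW76}. First, its cover for each $2$-hyperelementary subgroup is homotopy equivalent to a closed manifold. Second, some normal invariant lifts to one with zero surgery obstruction on the cover for a Sylow $2$-subgroup.
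\item Let $P$ be a generalised quaternion group of order at least $16$, acting non-trivially on a cyclic group $C_q$ of odd prime order, with non-cyclic kernel. Then $C_q\rtimes P$ does not act freely on $S^n$ \cite{Le73}.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thmx:B}}

Suppose that $G$ acts freely on $S^n$. Then (i) holds, (iii) follows from Theorem~\ref{thm:necessary}, and every involution is central \cite{Mi57}. Let $O$ be the largest normal subgroup of odd order. To prove (ii) we must show that $\ol G=G/O$ is isomorphic to $Q$.

By the Suzuki--Zassenhaus classification (see \cite[Section 2]{Ha15}), $\ol G$ is a generalised quaternion $2$-group, or $\SL_2(\ell)$ for an odd prime $\ell$, or the extension $\TL_2(\ell)$ of $\SL_2(\ell)$ by $C_2$. Each of these embeds in $\SL_2$ of an algebraically closed field. Now $G$ contains some $Q(8p,q)$ with $p,q$ prime. This group has no such embedding, since the normaliser of a semisimple element of order $pq$ acts on it through $\pm1$. So we may assume that $q$ divides $|O|$.

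By the Frattini argument, $G=O\cdot N_G(C_q)$. The $2$-primary part of the action of $N_G(C_q)$ on $C_q$ thus defines a non-trivial character $\epsilon_q:\ol G\to\{\pm1\}$. This excludes $\SL_2(\ell)$. It also excludes $\TL_2(\ell)$, by applying (4) to a Sylow $2$-subgroup of $N_G(C_q)$. Hence $\ol G$ is generalised quaternion. Then $p$ also divides $|O|$, and $\epsilon_p\ne\epsilon_q$. If $|\ol G|\ge16$, one of these two characters has non-cyclic kernel, which contradicts (4). This proves (ii).

Conversely, assume (i)--(iii). The Sylow subgroups of $O$ are cyclic, so subgroups of $O$ of the same order are conjugate. By the Frattini argument, the normaliser of each contains a Sylow $2$-subgroup of $G$. Every $2$-hyperelementary subgroup of $G$ is therefore conjugate into a subgroup $H=C_e\rtimes Q$. Such a subgroup has the form $G(a,b,c,d)$, and is admissible by (iii).

For an odd prime $p$ dividing $|G|$, put $\delta_p=1$ if a subgroup of order $p$ is inverted by some element of $G$, and $\delta_p=-1$ otherwise. This agrees with the earlier definition on each $H$. Call a generator $g$ of $H^{n+1}(G)$ \textit{standard} if $g|_Q=c_2(\rho)^\nu$ and its restriction to each odd Sylow subgroup has the form $-\delta_pr^2u^{2\nu}$, where $u$ generates $H^2$. Standard generators exist by (i), and restrict to standard generators on each $H$.

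We claim that every standard generator for $H$ is the $k$-invariant of a free action on $S^n$. For faithful $x$, the character $\chi_x^-$ is afforded by a free unitary representation $W$ of dimension four. Let $H$ act freely on a homology $3$-sphere $\Sigma$ with standard $k$-invariant $\kappa$. The join of $\Sigma$ with the unit sphere of $W^{\oplus k}$ is homeomorphic to $S^n$, by the double suspension theorem of Cannon and Edwards \cite{Ca79}. It carries a free action with $k$-invariant $\kappa\,c_4(W)^k$. The class $c_4(W)$ restricts to $c_2(\rho)^2$ on $Q$, and to the fourth power of a generator of $H^2$ on each odd Sylow subgroup. All standard $\kappa$ occur by Theorem~\ref{thm:sufficient}, so the claim follows.

Now let $g$ be a standard generator for $G$. By the claim and (2), $\sigma(g)$ has odd order. By (1), it follows that $\sigma(g)=-S(r)$ for some $r$ of odd order. Such an $r$ is a square, so $rg$ is again standard, and $X=X_{rg}$ may be taken to be finite. By the claim, its covers for the $2$-hyperelementary subgroups are homotopy equivalent to closed manifolds.

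Let $X_Q$ be the cover for $Q$. The map $X_Q\to X$ is a $\Z_{(2)}$-homology equivalence. Since $\mathrm{G/TOP}$ has no odd homotopy groups, $[X_Q,\mathrm{G/TOP}]$ is a finite $2$-group. So $[X,\mathrm{G/TOP}]\to[X_Q,\mathrm{G/TOP}]$ is onto. We can therefore choose a normal invariant of $X$ which lifts to that of a homotopy equivalence $S^n/Q\to X_Q$. By (3), $X$ is homotopy equivalent to a closed manifold. Its universal cover is homeomorphic to $S^n$ by the generalised Poincar\'e conjecture. \qed

\section{Families of admissible groups}\label{s:examples}

We now prove Theorem~\ref{thmx:C}. Write $\eta_r=\zeta_r+\zeta_r^{-1}$.

\subsection{Preliminaries on cyclotomic fields}

Let $q$ be an odd prime and let $k_q$ be the largest subfield of $\Q(\eta_q)$ of $2$-power degree.

\begin{lemma}\label{lemma:cyclotomic}
Let $p\ne q$ be an odd prime.
\begin{enumerate}[\normalfont(i)]
\item The element $\eta_q-2$ is a square in $\F_p(\eta_q)$ if and only if $p$ has odd order modulo $q$.
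\item A unit of $k_q$ which is $\sim1\bmod4$ is a square.
\item Suppose that $q\equiv1\bmod4$, that $p\equiv3\bmod4$, and that $p$ has odd order modulo $q$. Then a unit of $k_q$ which is a square modulo every prime above $p$ is a square.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A square root of $\eta_q-2$ generates $\F_p(\zeta_q)$ over $\F_p(\eta_q)$. These fields agree exactly when $-1$ is not a power of $p$ modulo $q$.

(ii) The square root of such a unit generates an extension unramified at all finite primes. So it suffices to show that the narrow class number of $k_q$ is odd. If it were even, $k_q$ would have a quadratic extension, unramified at finite primes and Galois over $\Q$. Being a central extension of a cyclic group, its Galois group would be abelian. Its inertia field at $q$ would be a quadratic field unramified at all finite primes, which is impossible.

(iii) The prime $p$ splits completely in $k_q$. The residue symbols give an equivariant map from units modulo squares to $\F_2[\Gal(k_q/\Q)]$, and these spaces have the same dimension. A cyclotomic unit congruent to a primitive root modulo $q$ has norm $-1$. Its norm to $k_q$ thus maps to an element of augmentation $1$, which generates the target. So the map is bijective.
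\end{proof}

We also use two elementary facts. In a Galois extension of odd degree, a unit which is a non-square modulo every prime above a given odd prime has a norm which is a non-square modulo that prime. If $p\equiv3\bmod4$, every non-zero square in an extension of $\F_p$ of odd degree has odd order.

\subsection{Proof of Theorem~\ref{thmx:C}}

(i) The field $K_{pq}=\Q(\eta_p,\eta_q)$ has odd degree over $k_q$. If $u$ satisfies (I$_{pq}$), then its norm to $k_q$ is a square by Lemma~\ref{lemma:cyclotomic}(ii). By Lemma~\ref{lemma:cyclotomic}(i), each of $p,q$ then has odd order modulo the other. Quadratic reciprocity gives $q\equiv1\bmod4$. If $v$ satisfies (II$_{pq}$), its norm to $\Q$ is $\pm1$ and is $\sim2^{(p-1)(q-1)/4}\bmod pq$. Reducing modulo $p$ shows that the norm is $1$. Reducing modulo $q$ then shows that $2$ is a square, so that $q\equiv1\bmod8$.

Conversely, assume the stated conditions. Then $\pi_q\sim1\bmod p$, and so is the square of any unit of $K_{pq}$. The odd power $\pi_p^{(p-1)/2}$ is $-p$ times the square of a unit. As $-p$ is a square modulo $q$, it is congruent to the square of a cyclotomic unit of $\Q(\eta_q)$ at the prime above $q$. Hence the square of some unit satisfies (I$_{pq}$). Let $\epsilon=\left(\frac2p\right)$. Since $2\epsilon$ is a square modulo $p$ and modulo $q$, Lemma~\ref{lemma:U} gives a unit $w\sim2\epsilon\bmod pq$. Then $\epsilon w$ satisfies (II$_{pq}$).

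Suppose that $2^j$ exactly divides $q-1$. Then $p$ has odd order if and only if it is a $2^j$th power modulo $q$. By the Chebotarev density theorem these primes $q$ have density $4^{-j}$, and $\sum_{j\ge3}4^{-j}=1/48$.

(ii) We may assume that the conditions of (i) hold, and must consider (I$_{pqr}$). The field $K_{pqr}=\Q(\eta_p,\eta_q,\eta_r)$ has odd degree over $k_q$. Up to squares of units, $\pi_p^{(p-1)/2}$ is $-p$ and $\pi_r^{(r-1)/2}$ is $r$. Put $\epsilon=\left(\frac rp\right)=\left(\frac{-p}r\right)$. Then $\pi_q\pi_r\sim\epsilon\bmod p$, and $\epsilon\pi_p$ is a square modulo every prime above $r$.

If $u$ satisfies (I$_{pqr}$), then $\epsilon u\sim1\bmod p$. By Lemma~\ref{lemma:cyclotomic}(iii), the norm of $\epsilon u$ to $k_q$ is a square. Considering the primes above $r$, Lemma~\ref{lemma:cyclotomic}(i) shows that $r$ has odd order modulo $q$.

Conversely, suppose that $r$ has odd order modulo $q$. Then $\pi_p\pi_q\sim\epsilon\bmod r$, and squares of units are $\sim1\bmod pr$. Since $-\epsilon pr$ is a square modulo $q$, we find as in (i) a unit $w$ with $w^2\sim\epsilon\pi_p\pi_r\bmod q$. Then $\epsilon w^2$ satisfies (I$_{pqr}$).

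(iii) Let $P\le\Q(\eta_a)^\times$ be generated by the numbers $2-\zeta-\zeta^{-1}$ with $\zeta^a=1$ and $\zeta\ne1$. Its elements are totally positive and are units at $2$, and it contains the primes dividing $a$. Put $K=\Q(\eta_a,\zeta_8)$.

We claim that $\zeta_{16}\notin K(P^{1/8})$. Otherwise, Kummer theory gives $-\beta=\gamma^8$ with $\beta\in P$ and $\gamma\in K$. Then $\beta=(\gamma\ol\gamma)^4$, so $\xi=\gamma/\ol\gamma$ is a primitive eighth root of unity and $\gamma/(1+\xi)$ is real. At a prime of $K$ above $2$, real elements have even valuation, whilst $\gamma$ is a unit and $1+\xi$ is a uniformiser. This is a contradiction.

By the Chebotarev density theorem, the primes $q\equiv9\bmod16$ which split completely in $K(P^{1/8})$ have positive density. For such $q$, every element of $P$ is $\sim1\bmod q$. In particular each prime $p\mid a$ has odd order modulo $q$, and so $\pi_q\sim1\bmod p$. For a squarefree divisor $e>1$ of $a$, define
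\[ U=\pi_q\prod_{1\ne f\mid e}(\eta_f-2)^{-\mu(f)},\qquad\text{where }\zeta_f=\prod_{p\mid f}\zeta_p \]
and $\mu$ is the M\"obius function. Then $U/\pi_p\sim1\bmod p$ for $p\mid e$, $U/\pi_q\sim-1\bmod q$, and $U\sim1\bmod4$. Applying Lemma~\ref{lemma:U} to an odd power of $U$ gives (I$_{eq}$). Condition (II$_{eq}$) follows as in (i), because $\left(\frac2p\right)$ is the same for all $p\mid a$.

(iv) For a prime $q\mid m$, we have $\pi_q^{(q-1)/4}=\beta_qw_q^2$, where $\beta_q$ is the norm of $\pi_q$ to $\Q(\sqrt q)$ and $w_q$ is a unit of $\Q(\eta_q)$. Let $p\ne q$ be another prime divisor of $m$. It has odd order modulo $q$, so the Sylow $2$-subgroup of $\F_p(\eta_q)^\times$ has order four. By Lemma~\ref{lemma:cyclotomic}(i), $\pi_q$ and $\beta_q$ have $2$-primary part $\pm1$ at each prime above $p$. The two signs for $\beta_q$ agree, since its norm is $q\sim1\bmod p$. So $\pi_q\sim\pm w_q^2\bmod p$, and also $w_p^2\sim\pm1\bmod p$. As $-1$ is a square modulo each $p$, Lemma~\ref{lemma:U} applies to an odd power of $\prod_{q\mid e}\pi_qw_q^{-2}$. Thus (I$_e$) holds for every mixed $e$.

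It remains to consider (II$_{pq}$) for primes $p,q\mid abc$. The equation $X^2-pqY^2=-1$ is soluble if and only if $\Q(\sqrt{pq})$ has a unit of norm $-1$. Such a unit has order four modulo the primes above $p$ and $q$. It is thus a non-square there, as is $2$. Multiplying it by a unit $w$ from Lemma~\ref{lemma:U} gives (II$_{pq}$).

Conversely, assume (II$_{pq}$). Taking a norm of odd degree and an odd power, we obtain a unit $v$ of $\Q(\sqrt p,\sqrt q)$ with $v\sim2\bmod pq$. Let $\xi_p$ be the fundamental unit of $\Q(\sqrt p)$. It has norm $-1$, so $\xi_p^2\sim-1\bmod p$. Scholz's reciprocity law $\bigl(\frac{\xi_p}{q}\bigr)=\bigl(\frac pq\bigr)_4\bigl(\frac qp\bigr)_4$ \cite[Chapter 5]{Lm00} shows that $\xi_p^2\sim1\bmod q$.

The norm of $v$ to $\Q(\sqrt p)$ is $\sim-1\bmod pq$, so it must equal $-\xi_p^{4i}$ for some $i$. Similarly, the norm to $\Q(\sqrt q)$ is $-\xi_q^{4j}$. Put $v'=v\,\xi_p^{-2i}\xi_q^{-2j}$. The product of the norms of $v$ to the three quadratic subfields is $\pm v^2$, and so $v'^2\in\Q(\sqrt{pq})$. The conjugate of $v'$ over $\Q(\sqrt{pq})$ is therefore $\pm v'$. Since $v'\sim(-1)^i2\bmod p$, the sign is $+$. Hence $v'\in\Q(\sqrt{pq})$. Its norm is $\sim4\sim-1\bmod p$, and so equals $-1$. \qed

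\end{document}
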